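\documentclass[a4paper,12pt]{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\title[Singular vectors on algebraic curves]{The dimension of singular vectors on algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\y}{\mathbf y}
\newcommand{\f}{\mathbf f}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\dimp}{\dim_{P}}
\newcommand{\dimh}{\dim_{H}}

\begin{document}

\begin{abstract}
We study the totally irrational singular vectors on a real algebraic curve in $\R^n$ which is defined over a number field and lies in no hyperplane. We show that they form a set of positive Hausdorff dimension and of packing dimension at least $\frac1{n+1}$, even when Dirichlet's theorem is required to be improved by a power. In particular, for every $n\geq2$ the real numbers $\xi$ with uniform exponent $\widehat w_n(\xi)>n$ form a set of Hausdorff dimension at least $\frac1{2n+1}$. The construction is modelled on the increasing digit subsystems of Jordan and Rams.
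\end{abstract}
\maketitle

\def\thefootnote{}
\footnote{2020 {\it Mathematics Subject Classification}: Primary 11J13, Secondary 11J83, 28A80}
\def\thefootnote{\arabic{footnote}}
\setcounter{footnote}{0}

\section{Introduction}

This paper concerns the size of the set of singular vectors on a curve. Fix $n\geq2$. For $\y\in\R^n$ and $T\geq1$ put
$$\psi_\y(T)=\min\{|p_0+p_1y_1+\dots+p_ny_n| : \mathbf p\in\Z^{n+1},\ 0<|\mathbf p|\leq T\}.$$
Dirichlet's theorem gives $\psi_\y(T)=O(T^{-n})$. The vector $\y$ is \emph{singular} if $T^n\psi_\y(T)\to0$, and its \emph{uniform exponent} is
$$\widehat\omega(\y)=\liminf_{T\to\infty}\frac{-\log\psi_\y(T)}{\log T}.$$
Thus $\widehat\omega(\y)\geq n$, and $\y$ is singular whenever the inequality is strict. Points of rational hyperplanes are singular for a trivial reason. All other points are called \emph{totally irrational}.

Let $\CC\subset\R^n$ be a real analytic arc such that
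\begin{enumerate}
\item\label{one} $\CC$ is contained in no affine hyperplane;
\item\label{two} $\CC$ is contained in an algebraic curve defined over $\Q$.
\end{enumerate}
We call $\CC$ an \emph{algebraic arc}, and the least degree $D$ of a curve as in (\ref{two}) is its \emph{degree}. Necessarily $D\geq n$. A curve defined over a number field satisfies (\ref{two}), since we may take the union of its conjugates. For $\gamma>0$ we write
$$\CC_\gamma=\{\y\in\CC:\y\text{ is totally irrational and }\widehat\omega(\y)\geq n+\gamma\},$$
and we put $\CC_+=\bigcup_{\gamma>0}\CC_\gamma$. Hausdorff and packing dimension are denoted by $\dimh$ and $\dimp$; see \cite{Fal} for the definitions. The main result is the following.

\begin{thm}\label{main}
Let $\CC\subset\R^n$ be an algebraic arc of degree $D$ and let $\rho=2(D-1)/(n-1)$. Then
$$\dimh\CC_+\geq\frac1{1+n\rho}.$$
More precisely, there is $C=C(n,D)$ such that $\dimh\CC_\gamma\geq\frac1{1+n\rho}-C\sqrt\gamma$ for all $\gamma>0$.
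\end{thm}

For packing dimension there is a larger bound, which does not depend on the degree.

\begin{thm}\label{packing}
For every algebraic arc $\CC\subset\R^n$,
$$\dimp\CC_+\geq\frac1{n+1}.$$
More precisely, $\dimp\CC_\gamma\geq\frac1{n+1}-C\sqrt\gamma$ for all $\gamma>0$, with $C=C(n,D)$.
\end{thm}

These results have their origin in the theory of continued fractions. When $n=1$ no irrational number is singular \cite{Kh}. The nearest substitute is a number whose digits tend to infinity, so that the associated modular geodesic spends a vanishing proportion of its time in each compact set. Good \cite{Good} proved that these numbers have dimension $\frac12$, and Ramharter \cite{Ram} proved the same for strictly increasing digits. Jordan and Rams \cite{JR} considered Gauss like systems whose $i$th map contracts by about $i^{-d}$. They showed that the condition $a_{i+1}>a_i^\rho$ on the digits, with $\rho>1$, gives Hausdorff dimension $1/(1+\rho(d-1))$ and packing dimension $1/d$. The bounds in Theorems \ref{main} and \ref{packing} are these two numbers with $d=n+1$. Indeed, each step of our construction chooses one of about $K$ digits and shrinks an interval by about $K^{-(n+1)}$, and $\rho$ limits the rate at which the digits can be forced to grow.

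For $n\geq2$ totally irrational singular vectors were constructed by Khintchine \cite{Kh}. The set of singular vectors in $\R^n$ has Hausdorff dimension $n^2/(n+1)$ by work of Cheung \cite{Ch} and Cheung and Chevallier \cite{CC}, and it has the same packing dimension \cite{DFSU}. So $\frac1{n+1}$ is the dimension to expect on a curve in general position. Kleinbock, Moshchevitin and Weiss \cite{KMW} found totally irrational singular vectors on every analytic manifold of dimension at least two which lies in no rational hyperplane. Their method needs pairs of rational hyperplanes which meet on the manifold, and does not apply to curves.

On curves, examples were found by Roy on the parabola \cite{Roy1} and on rational conics \cite{Roy2}; see also \cite{BL}. Very recently Moshchevitin \cite{Mo} found examples on the plane curves $(t,f(t))$ with $f\in\Q[t]$ of degree at least three. These are existence results. We know of no positive lower bound in the literature for the dimension on such curves, even for the parabola.

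The classical case is the curve $(\xi,\xi^2,\dots,\xi^n)$, for which $D=n$ and $\rho=2$. Here the uniform exponent is written $\widehat w_n(\xi)$, and its analogue for simultaneous approximation is written $\widehat\lambda_n(\xi)$. For transcendental $\xi$ the inequalities $\widehat w_n(\xi)>n$ and $\widehat\lambda_n(\xi)>1/n$ are equivalent by transference \cite{Ger}. Our theorems give:

\begin{cor}\label{veronese}
For every $n\geq2$ the set of transcendental real numbers $\xi$ with $\widehat w_n(\xi)>n$ and $\widehat\lambda_n(\xi)>1/n$ has, in every interval,
\begin{enumerate}
\item Hausdorff dimension at least $\frac1{2n+1}$;
\item packing dimension at least $\frac1{n+1}$.
\end{enumerate}
\end{cor}

These exponents go back to Davenport and Schmidt \cite{DS}. For $n\geq3$, whether the set in Corollary \ref{veronese} has any elements is recorded as an open problem in \cite{PR} and \cite{Po}. The Hausdorff bound falls short of the expected value $\frac1{n+1}$ by a factor smaller than two. We have not been able to close this gap, and we prove no upper bounds.

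Finally, in contrast with the theorem of \cite{KMW} for manifolds of higher dimension, it is not enough to exclude only rational hyperplanes in (\ref{one}).

\begin{thm}\label{lines}
For every odd $n\geq3$ there is a line in $\R^n$, defined over a number field and contained in no rational hyperplane, on which no totally irrational point is singular.
\end{thm}

The idea behind Theorems \ref{main} and \ref{packing} is as follows. A rational hyperplane keeps $\psi_\y$ small for a while near a point where it crosses the curve, and then it must be replaced by another one. Minkowski's theorem supplies a successor, but only just fails to improve on Dirichlet's theorem. If the first hyperplane crosses the curve at a small angle, it stays useful on a longer interval, and the same successor now gives a power saving. The successor need not cross at a small angle. We recover this property in a short second step, by making an arithmetic progression modulo one visit a small interval. Building Cantor sets from successive best approximations is familiar from \cite{Kh,Ch,CC}, and the mass distribution at the end is of the kind used in \cite{JR}.

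Section 2 contains the lemmas which make up one step of the construction. Theorems \ref{main} and \ref{packing} are proved in Section 3, and Theorem \ref{lines} in Section 4.

\section{Key Lemmas}

Parametrise a compact subarc of $\CC$ by an injective analytic map $\f=(f_1,\dots,f_n):J\to\R^n$ with $\f'\neq0$. All points of $J$ used below can be kept as close as we please to one interior point $x_0$, so the endpoints of $J$ play no role. Let $\LL=\Z^{n+1}$. We regard $S=(s_0,\dots,s_n)\in\R^{n+1}$ as the function
$$S(x)=s_0+s_1f_1(x)+\dots+s_nf_n(x),$$
and write $|S|$ for its Euclidean norm. Constants implied by $\ll$, $\gg$ and $\asymp$ depend only on $\f$. Thus $|S(x)|,|S'(x)|,|S''(x)|\ll|S|$ on $J$.

For $P\neq0$ let $h_P(S)$ be the length of the orthogonal projection of $S$ to $P^\perp$. If $P\in\LL$ is primitive, then $\LL$ projects onto a lattice of covolume $1/|P|$ in $P^\perp$. We call $R\in\LL$ \emph{primitive modulo $P$} if its projection is primitive in this lattice.

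The first lemma is a Liouville inequality. It is the only place where we use that $\CC$ is algebraic.

\begin{lem}\label{liouville}
There are an integer $q\geq2$ and a primitive $P_*\in\LL$ with the following property. If $P\in\LL$ is primitive, $P\equiv P_*\pmod q$, and $P(\alpha)=0$ with $\alpha\in J$, then
$$|S(\alpha)|\gg|P|^{-D}h_P(S)^{-(D-1)}\qquad\text{for all }S\in\LL\setminus\Z P.$$
\end{lem}

\begin{proof}
Let $\Gamma\subset\mathbb P^n$ be the smallest projective curve over $\Q$ containing $\CC$. It is irreducible over $\Q$ and has degree $D$. Let $\Gamma_0$ be its geometric component containing $\CC$. By (\ref{one}), neither $\Gamma_0$ nor any of its conjugates lies in a hyperplane.

The variety of pairs consisting of a hyperplane and a point of $\Gamma$ on it is irreducible over $\Q$, and has degree $D$ over the space $\mathbb P^n$ of hyperplanes. By Hilbert's irreducibility theorem, every rational hyperplane outside a thin set meets $\Gamma$ in $D$ distinct points which are conjugate over $\Q$. A thin set is not dense in $\prod_{p\in\Sigma}\mathbb P^n(\Q_p)$ for a suitable finite set $\Sigma$ of primes \cite[\S3.3 and Theorem 3.5.3]{Se}. So we can choose $q$ and $P_*$ such that every $P\equiv P_*\pmod q$ avoids the thin set.

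Let $\Phi$ be the Chow form of $\Gamma$ \cite[Chapter 3]{GKZ}. It has integer coefficients and is homogeneous of degree $D$ in each of its two arguments, and
$$\Phi(P,S)=\prod_{i=1}^D S\cdot\mathbf a_i,$$
where $\mathbf a_1,\dots,\mathbf a_D\in\mathbb C^{n+1}$ represent the points of $\Gamma$ on $P$. We take $\mathbf a_1$ proportional to $(1,\f(\alpha))$. The norm of a product of $D$ linear forms is comparable with the product of their norms, so $\prod|\mathbf a_i|\ll|P|^D$.

Suppose that $\Phi(P,S)=0$ for some $S\in\LL\setminus\Z P$. Then $S$ vanishes at one of the $\mathbf a_i$, and hence at all of them. Some nonzero combination of $P$ and $S$ vanishes at one further point of $\Gamma_0$. This hyperplane meets $\Gamma_0$ in more than $\deg\Gamma_0$ points, so it contains $\Gamma_0$, which is impossible. Therefore $|\Phi(P,S)|\geq1$. Since $P\cdot\mathbf a_i=0$ we have $|S\cdot\mathbf a_i|\leq h_P(S)|\mathbf a_i|$, and so
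$$1\ll|S(\alpha)|\,h_P(S)^{D-1}|P|^D.\qedhere$$
\end{proof}

For the curve of Corollary \ref{veronese} one can take $q=2$ and any $P_*$ which is irreducible of degree $n$ modulo $2$. Then $\Phi$ is the resultant.

A \emph{node} is a primitive $P\equiv P_*\pmod q$ together with a chosen zero $\alpha\in J$, called its \emph{root}. Its \emph{height} is $H=|P|$ and its \emph{slope} is $s=|P'(\alpha)|/H\ll1$. We attach to it the interval
$$I(P)=[\alpha-H^{-n-1},\alpha+H^{-n-1}].$$
New nodes are made from old ones by the next lemma.

\begin{lem}\label{pencil}
There is $c_0>0$ such that the following hold.
\begin{enumerate}
\item If $Q'(\alpha)\neq0$ and $|Q|\,|Q(\alpha)|\leq c_0|Q'(\alpha)|^2$, then $Q$ has a zero $\beta$ with
$$|\beta-\alpha|\asymp|Q(\alpha)/Q'(\alpha)|,\qquad\tfrac12\leq Q'(\beta)/Q'(\alpha)\leq2.$$
\item If $P$ is a node and $|\beta-\alpha|\leq c_0s$, then $|P(\beta)|\asymp sH|\beta-\alpha|$.
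\item Let $P$ be a node, let $R$ be primitive modulo $P$, and let $u\geq q$ be a power of $q$. For $k\equiv1\pmod q$ the vector $Q_k=uR+kP$ is primitive and congruent to $P_*$ modulo $q$. If $Q_k(\alpha_k)=Q_l(\alpha_l)=0$, then
$$|\alpha_k-\alpha_l|\gg|k-l|\,|P(\alpha_l)|/|Q_k|.$$
\end{enumerate}
\end{lem}

\begin{proof}
The first two parts follow from $|S''|\ll|S|$ and the mean value theorem. In the third, $P$ and $R$ extend to a basis of $\LL$ and $\gcd(u,k)=1$, so $Q_k$ is primitive. The last inequality follows from $(k-l)P(\alpha_l)=Q_k(\alpha_l)-Q_k(\alpha_k)$.
\end{proof}

From now on $\eta>0$ is small in terms of $n$ and $D$, and $\sigma=\eta^2$. All heights are assumed large in terms of $\eta$ and $\f$. We call a node \emph{flat} if
$$\tfrac1{10}H^{-\sigma}\leq s\leq10H^{-\sigma}.$$

\begin{lem}\label{start}
There are flat nodes of arbitrarily large height whose roots tend to $x_0$.
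\end{lem}

\begin{proof}
As $n\geq2$, there are $G,L\in\R^{n+1}$ with $|G|=1$, $G(x_0)=G'(x_0)=L(x_0)=0$ and $L'(x_0)=1$. For large $Y$ we choose a primitive $P\equiv P_*\pmod q$ within $O(Y^{1/4})$ of $YG+Y^{1-\sigma}L$. To do this, first fix coordinates $p_1\neq0,p_2,\dots,p_n$ in the right residue classes, within $O(1)$ of their targets. The sieve of Eratosthenes then gives $p_0$ in the right class, within $O(Y^{1/4})$ of its target, and divisible by no prime which divides $p_1$ but not $q$. The primes dividing $q$ cause no trouble, since $P_*$ is primitive.

Now $|P|\sim Y$, $P(x_0)=O(Y^{1/4})$ and $P'(x_0)\sim Y^{1-\sigma}$. Lemma \ref{pencil}(1) gives the required root.
\end{proof}

The next lemma produces many flat nodes near any node which has an unusually good approximation.

\begin{lem}\label{flatten}
Let $P$ be a node with root $\alpha$, height $H$ and slope $s$. Suppose that $R\in\LL\setminus\Z P$ and $Y$ satisfy
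$$s\geq8Y^{-\sigma},\qquad\max\{H,h_P(R)\}\leq Y^{1-2\sigma},\qquad\Theta:=\frac{HY^n|R(\alpha)|}{h_P(R)}\leq Y^{-2\sigma}.$$
Then there are flat nodes $Q_k$ with roots $\alpha_k$, indexed by $\gg Y^{1-\sigma}/H$ integers $k$, such that $Y/2\leq|Q_k|\leq2qY$ and
\begin{gather*}
|\alpha_k-\alpha|\ll H^{-1}Y^{-n-\sigma},\qquad|P(\alpha_k)|\ll Y^{-n-\sigma},\\
|\alpha_k-\alpha_l|\gg|k-l|\,\Theta Y^{-n-1-\sigma}.
\end{gather*}
\end{lem}

\begin{proof}
Dividing $R$ by an integer modulo $P$ decreases $h_P(R)$ and leaves $\Theta$ unchanged. So we may assume that $R$ is primitive modulo $P$. Let $R^*$ be the vector of $R+\R P$ whose derivative vanishes at $\alpha$. Then
$$h_P(R)\leq|R^*|\ll h_P(R)/s\ll Y^{1-\sigma}.$$
Hence there is a power $u\geq q$ of $q$ for which $Y_1=u|R^*|$ lies in $[Y,qY]$. Write
$$Q_k=uR+kP=uR^*+\kappa P,$$
so that $\kappa-k$ is independent of $k$. We use the integers $k\equiv1\pmod q$ for which
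$$Y_1^{1-\sigma}\leq\kappa sH\leq2Y_1^{1-\sigma}.$$
There are $\gg Y^{1-\sigma}/H$ of them, as this quantity is at least $Y^\sigma$.

For these $k$ we have $|\kappa P|\leq Y_1/4$, so $\frac34Y_1\leq|Q_k|\leq\frac54Y_1$. Also $|Q_k'(\alpha)|=\kappa sH$. The value $|Q_k(\alpha)|=Y_1|R(\alpha)|/|R^*|$ satisfies
$$s\Theta H^{-1}Y^{1-n}\ll|Q_k(\alpha)|\ll\Theta H^{-1}Y^{1-n}.$$
Lemma \ref{pencil}(1) gives a root $\alpha_k$ which makes $Q_k$ a flat node, with
$$s\Theta H^{-1}Y^{\sigma-n}\ll|\alpha_k-\alpha|\ll\Theta H^{-1}Y^{\sigma-n}.$$
By Lemma \ref{pencil}(2),
$$\Theta Y^{-n-\sigma}\ll s^2\Theta Y^{\sigma-n}\ll|P(\alpha_k)|\ll\Theta Y^{\sigma-n}\leq Y^{-n-\sigma}.$$
The separation of the roots follows from Lemma \ref{pencil}(3).
\end{proof}

For the rest of this section $P$ is a flat node with root $\alpha$, height $H$ and slope $s$, and $h=h_P$. Put
$$\tau=\frac{(n+1)(D-1)}{(n-1)D},\qquad X_0=H^{1+\eta},\qquad X=X_0^\tau,\qquad Z=H^{(\rho+1)\sigma}.$$
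We have
\begin{equation}\label{tau}
1+\tfrac1n\leq\tau\leq\rho,\qquad D-1+D\tau=n\rho,
\end{equation}
and $Y^\sigma\leq Z$ whenever $Y\leq H^{\rho+1}$. We write $A\lessapprox B$ if $A\leq Z^cB$ for a constant $c$ depending only on $n$ and $D$. Only finitely many such constants will occur. As $\sigma=\eta^2$, we may assume that $Z^c\leq H^{\eta/2}$ for each of them.

We say that $R\in\LL\setminus\Z P$ is \emph{good at $Y$} if
\begin{equation}\label{good}
h(R)\leq Z^{-2}Y\qquad\text{and}\qquad HY^n|R(\alpha)|\leq Z^{-2}h(R).
\end{equation}
If there is a good vector we will be able to apply Lemma \ref{flatten} directly. We call $P$ \emph{regular} if no vector is good at any $Y\in[X_0,XH^\eta]$. The next three lemmas deal with regular nodes.

\begin{lem}\label{regular}
Let $P$ be regular, $X\leq Y\leq XH^\eta$ and $R\in\LL\setminus\Z P$. If $h(R)\leq Z^{-2}Y$, then
$$HY^{n-1}|R(\alpha)|\gg Z^{-4}.$$
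In particular $h(R)\lessapprox X$ implies $|R(\alpha)|\gtrapprox H^{-1}X^{1-n}$.
\end{lem}

\begin{proof}
Let $Y'=\max\{X_0,Z^2h(R)\}\leq Y$. The first condition in (\ref{good}) holds at $Y'$, so the second fails. If $Y'=Z^2h(R)$, this says that $H(Y')^{n-1}|R(\alpha)|>Z^{-4}$, and we are done.

If $Y'=X_0$, it says that $|R(\alpha)|>h(R)/(Z^2HX_0^n)$. Raise this to the power $D-1$ and multiply by the inequality of Lemma \ref{liouville}. The factors $h(R)$ cancel, and since $H\leq X_0$ we get
$$|R(\alpha)|\gg H^{-1}\left(Z^2X_0^{n+1}\right)^{-(D-1)/D}\geq Z^{-2}H^{-1}X^{1-n}.\qedhere$$
\end{proof}

The following lemma is where flatness gives a gain over Dirichlet's theorem. Let $\epsilon=H^{-\sigma/(n-1)}$, so that $s\asymp\epsilon^{n-1}$.

\begin{lem}\label{first}
Let $P$ be regular. There are $R\in\LL\setminus\Z P$ with
$$|R|\ll X,\qquad H^{-1}X^{1-n}\lessapprox|R(\alpha)|\lessapprox H^{-1}X^{1-n},$$
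and an interval of length $\gtrapprox X/H$ in the range $|k|\ll X/H$, with the following property. For every $k\equiv1\pmod q$ in this interval, $Q_k=qR+kP$ is a node of slope $\gg H^{-\sigma}$ and height $X\lessapprox|Q_k|\ll X$. The roots $\alpha_k$ satisfy
\begin{gather*}
|\alpha_k-\alpha|\lessapprox H^{-1}X^{-n},\qquad|P(\alpha_k)|\ll\epsilon|Q_k|^{-n},\\
|\alpha_k-\alpha_l|\gtrapprox|k-l|X^{-n-1}.
\end{gather*}
\end{lem}

\begin{proof}
Let $\mathbf a=(1,\f(\alpha))$ and $\mathbf b=(0,\f'(\alpha))$, so that $S(\alpha)=S\cdot\mathbf a$ and $S'(\alpha)=S\cdot\mathbf b$. Note that $\mathbf a\in P^\perp$. The component of $\mathbf b$ orthogonal to $\mathbf a$ has length $\gg1$, while its component along $P$ has the small length $s$. Hence there is a unit vector $\mathbf e$, orthogonal to $P$ and $\mathbf a$, with $\mathbf e\cdot\mathbf b\gg1$.

Write the projection of $R$ to $P^\perp$ as $\widetilde R=t\mathbf e+R^\perp$, with $R^\perp$ orthogonal to $\mathbf e$. The inequalities
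\begin{equation}\label{body}
|t|\leq X,\qquad|R^\perp|\leq\epsilon X,\qquad|R(\alpha)|\leq C_1\epsilon^{2-n}H^{-1}X^{1-n}
\end{equation}
define a symmetric convex body in $P^\perp$ of volume $\asymp C_1/H$. For a suitable constant $C_1$, Minkowski's theorem gives a solution $R\in\LL$ which is primitive modulo $P$. After adding a multiple of $P$ we have $|R|\ll X$. The lower bound for $|R(\alpha)|$ comes from Lemma \ref{regular}.

Put $X'=\max\{|t|,\epsilon X\}$ and write $Q_k=q\widetilde R+\kappa P$. We use the interval of $k$ on which $X'\leq|\kappa|H\leq2X'$, choosing the sign of $\kappa$ so that $\kappa P'(\alpha)$ and $\widetilde R'(\alpha)$ do not have opposite signs. Then
$$|Q_k|\asymp X',\qquad|Q_k'(\alpha)|\geq\max\{sX',|\widetilde R'(\alpha)|\}.$$
As $Q_k(\alpha)=qR(\alpha)$, Lemma \ref{pencil} gives a root $\alpha_k$, at which $Q_k$ has slope $\gg s$, with
$$|\alpha_k-\alpha|\asymp\frac{|R(\alpha)|}{|Q_k'(\alpha)|},\qquad|P(\alpha_k)|\asymp\frac{sH|R(\alpha)|}{|Q_k'(\alpha)|}.$$
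This gives the bound for $|\alpha_k-\alpha|$. It also gives $|P(\alpha_k)|\gtrapprox X^{-n}$, and so the separation follows from Lemma \ref{pencil}(3).

It remains to bound $|P(\alpha_k)|$ from above. We have $\widetilde R'(\alpha)=t\,\mathbf e\cdot\mathbf b+O(\epsilon X)$. If $|t|$ exceeds a large constant multiple of $\epsilon X$, then $|Q_k'(\alpha)|\gg X'$, and by (\ref{body})
$$|P(\alpha_k)|(X')^n\ll sH|R(\alpha)|X^{n-1}\ll s\epsilon^{2-n}\ll\epsilon.$$
Otherwise $X'\ll\epsilon X$. We then use $|Q_k'(\alpha)|\geq sX'$ to get
$$|P(\alpha_k)|(X')^n\ll H|R(\alpha)|(\epsilon X)^{n-1}\ll\epsilon.\qedhere$$
\end{proof}

The nodes $Q_k$ need not be flat. We now show that many of them can be flattened after only a small further increase in height.

\begin{lem}\label{second}
Let $P$ be regular and let $Q_k$ be as in Lemma \ref{first}. There is $Y$ with $Z^3X\leq Y\lessapprox X$ such that, for $\gtrapprox X/H$ of the indices $k$, the node $Q_k$ satisfies the hypotheses of Lemma \ref{flatten} with this $Y$ and some vector of $\LL\setminus\Z Q_k$.
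\end{lem}

\begin{proof}
On $\R^{n+1}/\R P$ we use the norm
$$\|S\|=\max\{h(S)/X,\ HX^{n-1}|S(\alpha)|\}.$$
Its unit ball has volume $\asymp1/H$, and $1/H$ is the covolume of $\LL/\Z P$. By Lemma \ref{regular} the first minimum $\lambda_1$ of this lattice is $\gg Z^{-4}$. By Minkowski's second theorem all its minima are therefore $\lessapprox1$. Choose $S\in\LL$, independent of $P$ and $R$, with $\|S\|\lessapprox1$ and $|S|\lessapprox X$. Note that $\|R\|\lessapprox1$ as well. We claim that
\begin{equation}\label{far}
\|S-\lambda R\|\gtrapprox1\qquad\text{for all }\lambda\in\R.
\end{equation}
Indeed, let $A=\lambda_1/(2\|R\|)$. There are integers $(a,b)\neq(0,0)$ with $|a+b\lambda|\leq A$ and $|b|\leq1/A$. Then
$$\lambda_1\leq\|aR+bS\|\leq\lambda_1/2+\|S-\lambda R\|/A,$$
which gives (\ref{far}).

Write $k=1+qj$, and consider $U=S+mP$ with $m\in\Z$. Put $\theta=S(\alpha)/R(\alpha)$, so that $|\theta|\lessapprox1$. Since $P(\alpha)=0$, a direct calculation gives
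\begin{equation}\label{wronskian}
Q_k'(\alpha)U(\alpha)-Q_k(\alpha)U'(\alpha)=qP'(\alpha)R(\alpha)\,(j\theta+\phi-m),
\end{equation}
where
$$\phi=\frac\theta q+\frac{\theta R'(\alpha)-S'(\alpha)}{P'(\alpha)}$$
does not depend on $j$ or $m$, and $|\phi|\lessapprox X/H$.

Let $X^{-1}\leq\delta\leq1$, and suppose that
\begin{equation}\label{hit}
|j\theta+\phi-m|\leq\delta.
\end{equation}
Then $|m|\lessapprox X/H$, and so $|U|\lessapprox X$. By Taylor's theorem and $Q_k(\alpha_k)=0$, the left side of (\ref{wronskian}) equals
$$Q_k'(\alpha)U(\alpha_k)+O\left(|Q_k|\,|U|\,|\alpha_k-\alpha|^2\right).$$
As $|Q_k'(\alpha)|\gtrapprox X$, we obtain
\begin{equation}\label{small}
|U(\alpha_k)|\lessapprox\delta X^{-n}+X^{1-2n}\lessapprox\delta X^{-n}.
\end{equation}

We also need a lower bound for $h_{Q_k}(U)$. Let $V$ be the projection of $U$ to $Q_k^\perp$. Modulo $\R P$ it has the form $S-\lambda R$, so $\|V\|\gtrapprox1$ by (\ref{far}). On the other hand $V(\alpha_k)=U(\alpha_k)$, so
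$$|V(\alpha)|\ll|U(\alpha_k)|+|V|\,|\alpha_k-\alpha|.$$
Together with (\ref{small}) this gives $\|V\|\lessapprox|V|/X+H/X$. Since $H/X\leq H^{-1/n}$, we conclude that $h_{Q_k}(U)=|V|\gtrapprox X$.

We have shown that there is $c_1=c_1(n,D)>0$, independent of $\delta$, such that (\ref{hit}) implies
$$0<h_{Q_k}(U)\leq Z^{c_1}X,\qquad\frac{|Q_k|\,|U(\alpha_k)|}{h_{Q_k}(U)}\leq Z^{c_1}\delta X^{-n}.$$
Now choose
$$Y=Z^{c_1+3}X,\qquad\delta=Z^{-c_1-2}(X/Y)^n.$$
Then $|Q_k|$ and $h_{Q_k}(U)$ are at most $Z^{-2}Y\leq Y^{1-2\sigma}$. The quantity $\Theta$ of Lemma \ref{flatten}, formed with $Q_k$ and $U$, is at most $Z^{-2}\leq Y^{-2\sigma}$. The slope of $Q_k$ is $\gg H^{-\sigma}$, which exceeds $8Y^{-\sigma}$ because $Y\geq H^{1+\eta}$. So all the hypotheses of Lemma \ref{flatten} hold.

It remains to count the $j$ for which (\ref{hit}) has a solution $m$. By Dirichlet's theorem there are integers $l,l'$ with $1\leq l\leq1/\delta$ and $|l\theta-l'|\leq\delta$. The vector $lS-l'R$ is not in $\Z P$, and $h(lS-l'R)\lessapprox X$. So Lemma \ref{regular} gives
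$$|l\theta-l'|=\frac{|(lS-l'R)(\alpha)|}{|R(\alpha)|}\gtrapprox1.$$
Each time $j$ is increased by $l$, the point $j\theta+\phi$ moves round $\R/\Z$ by a step whose length is at most $\delta$ and is $\gtrapprox1$. Hence, for some $c_2=c_2(n,D)$, every block of $\lceil Z^{c_2}\rceil$ consecutive values of $j$ contains a solution of (\ref{hit}). There are $\gtrapprox X/H$ consecutive values of $j$ available, and the lemma follows.
\end{proof}

We can now state the inductive step. Put
\begin{equation}\label{gamma}
\gamma=\frac{\eta^2}{n(\rho+1)}.
\end{equation}
From here on $C$ denotes constants depending only on $n$ and $D$.

\begin{lem}\label{step}
For every flat node $P$ of large height $H$ there are a number $Y$ with $H^{1+\eta}\leq Y\leq H^{\rho+C\eta}$ and a family $\mathcal F(P)$ of $\gtrapprox Y/H$ flat nodes such that
\begin{enumerate}
\item each $Q\in\mathcal F(P)$ satisfies $Y/2\leq|Q|\leq2qY$ and $I(Q)\subset I(P)$;
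\item the roots of distinct members of $\mathcal F(P)$ are at distance at least $4(Y/2)^{-n-1}$;
\item if $Q\in\mathcal F(P)$ and $\xi\in I(Q)$, then $\psi_{\f(\xi)}(T)\leq T^{-n-\gamma}$ for $H\leq T\leq|Q|$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $P$ is not regular, so that some $R$ is good at some $Y\in[X_0,XH^\eta]$. By Lemma \ref{liouville}, $R(\alpha)\neq0$. We may therefore increase $Y$ until the second inequality in (\ref{good}) is an equality. As $h(R)\leq XH^\eta$, Lemma \ref{liouville} and (\ref{tau}) give
$$Y^n=\frac{h(R)}{Z^2H|R(\alpha)|}\ll H^{D-1}h(R)^D\leq H^{n\rho+C\eta}.$$
So $Y$ is in the required range. In particular $Y^\sigma\leq Z$, and Lemma \ref{flatten} applies with $\Theta=Z^{-2}$. It gives $\gtrapprox Y/H$ flat nodes $Q_k$, with
$$|\alpha_k-\alpha_l|\gtrapprox|k-l|Y^{-n-1}.$$
We keep a set of indices which are $Z^c$ apart, for a suitable $c$. This leaves $\gtrapprox Y/H$ nodes and gives (2). Part (1) follows from $|\alpha_k-\alpha|\ll H^{-1}Y^{-n}\leq H^{-n-1-n\eta}$. If $\xi\in I(Q_k)$, then
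$$|P(\xi)|\ll|P(\alpha_k)|+HY^{-n-1}\ll Y^{-n-\sigma}.$$
Hence $|P(\xi)|\leq|Q_k|^{-n-\gamma}$, which gives (3).

Now suppose that $P$ is regular, and take $Y$ from Lemma \ref{second}. It is in the required range by (\ref{tau}). For each index $k$ supplied by that lemma, apply Lemma \ref{flatten} to $Q_k$ and select one of the resulting flat nodes. Call it $P_k$ and call its root $\beta_k$. Then $Y/2\leq|P_k|\leq2qY$ and
$$|\beta_k-\alpha_k|\lessapprox X^{-n-1},\qquad|Q_k(\beta_k)|\ll Y^{-n-\sigma}.$$
By Lemma \ref{first} we have $|\alpha_k-\alpha_l|\gtrapprox|k-l|X^{-n-1}$. So keeping indices which are $Z^c$ apart, for a suitable $c$, gives (2) for the roots $\beta_k$ and leaves $\gtrapprox Y/H$ nodes. Part (1) follows from $|\beta_k-\alpha|\lessapprox H^{-1}X^{-n}$.

Finally let $\xi\in I(P_k)$. Then $|\xi-\alpha_k|\lessapprox X^{-n-1}$, and since $H/X\leq H^{-1/n}$ we get
$$|P(\xi)|\ll|P(\alpha_k)|+H|\xi-\alpha_k|\ll\epsilon|Q_k|^{-n}.$$
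Similarly, since $X/Y\leq Z^{-3}$,
$$|Q_k(\xi)|\ll|Q_k(\beta_k)|+XY^{-n-1}\ll Y^{-n-\sigma}.$$
We have $|Q_k|\leq H^{\rho+1}$, so $|Q_k|^{-\gamma}\geq H^{-\sigma/n}$, and this exceeds $\epsilon$ by a positive power of $H$. Therefore
$$|P(\xi)|\leq|Q_k|^{-n-\gamma},\qquad|Q_k(\xi)|\leq|P_k|^{-n-\gamma}.$$
So (3) is witnessed by $P$ when $T\leq|Q_k|$, and by $Q_k$ when $|Q_k|\leq T\leq|P_k|$.
\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{packing}}

Both theorems are proved with the same set. It is enough to treat small $\gamma$, since otherwise the stated bounds are negative once $C$ is large. We define $\eta$ by (\ref{gamma}), so that $\eta\leq C\sqrt\gamma$.

Use Lemma \ref{start} to choose a flat node $P_0$ of large height $H_0$. We build a tree with root $P_0$ by declaring the members of $\mathcal F(P)$ to be the children of $P$. Let $E$ be the set of $\xi$ which lie in $I(P)$ for some node $P$ of each generation. By parts (1) and (2) of Lemma \ref{step}, the intervals of a given generation are disjoint. So each $\xi\in E$ determines a branch $P_0,P_1,P_2,\dots$, whose heights satisfy $H_{j+1}\geq H_j^{1+\eta/2}$. By induction on $j$, the same two properties show that
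\begin{equation}\label{alone}
B(\xi,H_j^{-n-1})\text{ meets no interval of generation $j$ other than }I(P_j).
\end{equation}

Part (3) of Lemma \ref{step} gives $\psi_{\f(\xi)}(T)\leq T^{-n-\gamma}$ for all $\xi\in E$ and $T\geq H_0$. Each hyperplane meets $\f(J)$ in finitely many points. Hence all but countably many points of $\f(E)$ belong to $\CC_\gamma$. As $\f$ is bi-Lipschitz, it suffices to bound the dimensions of $E$.

Let $\mu$ be the probability measure on $E$ which divides the mass of each interval equally among its children. Let $Y_j$ be the number attached to $P_j$ by Lemma \ref{step}, and let $N_j=\#\mathcal F(P_j)$. Since $Y_j\asymp H_{j+1}$, we have $N_j\geq H_{j+1}H_j^{-1-C\eta^2}$. We also have $\sum_{i<j}\log H_i\leq(2/\eta)\log H_j$. It follows that
\begin{equation}\label{mass}
\mu(I(P_j))=\prod_{i<j}N_i^{-1}\leq\frac{H_0}{H_j}\prod_{i<j}H_i^{C\eta^2}\leq H_0H_j^{-1+C\eta}.
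\end{equation}

\subsection*{Proof of Theorem \ref{main}}
Let $\xi\in E$ and $H_{j+1}^{-n-1}<r\leq H_j^{-n-1}$. By (\ref{alone}), the only interval of generation $j$ which meets $B(\xi,r)$ is $I(P_j)$. By part (2) of Lemma \ref{step}, the ball meets $\ll rY_j^{n+1}$ of its children. Moreover
$$Y_j^{n+1}/N_j\leq H_j^{1+C\eta^2}Y_j^n\leq H_j^{1+n\rho+C\eta}.$$
Hence, for every $t\in(0,1)$,
\begin{align*}
\mu(B(\xi,r))&\ll\mu(I(P_j))\min\left\{1,\ rH_j^{1+n\rho+C\eta}\right\}\\
&\leq H_0H_j^{-1+C\eta}\left(rH_j^{1+n\rho+C\eta}\right)^t.
\end{align*}
With $t=(1-C\eta)/(1+n\rho+C\eta)$ the powers of $H_j$ cancel, and $\mu(B(\xi,r))\ll H_0r^t$. The mass distribution principle gives $\dimh E\geq t$, and therefore
$$\dimh\CC_\gamma\geq\frac1{1+n\rho}-C\sqrt\gamma.$$
Letting $\gamma\to0$ gives the bound for $\CC_+$. \qed

\subsection*{Proof of Theorem \ref{packing}}
Take $r=H_j^{-n-1}$. By (\ref{alone}) and (\ref{mass}) we have $\mu(B(\xi,r))\leq H_0H_j^{-1+C\eta}$. So for every $\xi\in E$,
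$$\limsup_{r\to0}\frac{\log\mu(B(\xi,r))}{\log r}\geq\frac{1-C\eta}{n+1}.$$
By \cite[Proposition 2.3]{Fal} the right side is a lower bound for $\dimp E$. This gives the bound for $\CC_\gamma$, and letting $\gamma\to0$ gives the bound for $\CC_+$. \qed

\medskip
Corollary \ref{veronese} follows by applying both theorems to an arbitrary subarc of the curve $(\xi,\dots,\xi^n)$ and discarding the countably many algebraic values of $\xi$.

\section{Proof of Theorem \ref{lines}}

We carry out Khintchine's argument for $n=1$ over a number field. Write $n=2d-1$ with $d\geq2$. Let $K\subset\R$ be a number field of degree $d$, and let $1,\omega_2,\dots,\omega_d$ be a basis of its ring of integers $\mathcal O_K$. Consider the line
$$\y(x)=(\omega_2,\dots,\omega_d,\ x,\ \omega_2x,\dots,\omega_dx),\qquad x\in\R.$$
A nonzero vector $\mathbf p\in\Z^{n+1}$ takes the value $A+Bx$ at $\y(x)$. Here $A,B\in\mathcal O_K$ are not both zero, and all their conjugates are $\ll|\mathbf p|$, with constants depending on $K$. So the line lies in no rational hyperplane, and $\y(x)$ is totally irrational exactly when $x\notin K$.

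Suppose that $\y(x)$ is singular. Then for $T_j=2^j$ there are such pairs $(A_j,B_j)$, with conjugates $\ll T_j$, for which
$$|A_j+B_jx|=o(T_j^{-n}).$$
A nonzero element of $\mathcal O_K$ whose conjugates are $\ll T_j$ has absolute value $\gg T_j^{1-d}$. Hence $B_j\neq0$ for large $j$, and
$$|x+A_j/B_j|\ll T_j^{d-1-n}\to0.$$
Now consider
$$\Delta_j=A_jB_{j+1}-A_{j+1}B_j=B_{j+1}(A_j+B_jx)-B_j(A_{j+1}+B_{j+1}x).$$
We have $|\Delta_j|=o(T_j^{1-n})$, and the other $d-1$ conjugates of $\Delta_j$ are $\ll T_j^2$. Since $n-1=2(d-1)$, the norm of $\Delta_j$ tends to zero. Thus $\Delta_j=0$ for all large $j$, and the sequence $A_j/B_j$ is eventually constant. It follows that $x\in K$, so $\y(x)$ is not totally irrational. \qed

\end{document}
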